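\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Var}{\operatorname{Var}}

\title{Spectral gap and relaxation of the planar stochastic\\ Ising model below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the Glauber dynamics of the Ising model on $\Z^2$ at an arbitrary temperature below the critical one. We prove that its spectral gap in a square of side $N$ with plus boundary condition is of exact order $1/N$. We also prove that the spin autocorrelation in the plus phase lies between $e^{-C\sqrt t}$ and $e^{-c\sqrt t}$ for large $t$, as Huse and Fisher conjectured in 1987. The proofs treat the phase boundary as a one-dimensional nongradient system.
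\end{abstract}

\section{Introduction}
This paper determines the rate at which the two-dimensional stochastic Ising model relaxes in a pure phase. The rate is governed by the motion of phase boundaries, which we analyze with tools from the theory of nongradient hydrodynamic limits.

In the SOS approximation a phase boundary is the graph of an integer function, whose height differences form a conservative particle system. If the differences are restricted to $0,\pm1$, this is the two-species exclusion process. For that process Sasada \cite{Sa} proved a diffusive hydrodynamic limit and a spectral gap of order at least $N^{-2}$. Suppose that a true Ising boundary is diffusive too, as in the theories of Lifshitz \cite{Li} and Spohn \cite{Sp}. Then a minus droplet of diameter $N$ lives for a time of order $N^2$, while its probability in the plus phase is $e^{-cN}$. From this picture Huse and Fisher \cite{HF} predicted that correlations decay like $e^{-c\sqrt t}$. It also predicts a spectral gap of order $N/N^2$ in a box with plus boundary condition \cite{BM}. We prove both predictions at all subcritical temperatures, with no logarithmic corrections.

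Bodineau and Martinelli \cite{BM} showed that the gap is at most $1/N$ up to logarithms. In the opposite direction, the mixing time was bounded at low temperature by $\exp(N^{1/2+\e})$ in \cite{Ma} and by $\exp(N^\e)$ in \cite{MT}. It was bounded by $N^{O(\log N)}$ at all subcritical temperatures in \cite{LMST}, and very recently Ganguly and Gheissari \cite{GG} obtained a polynomial bound. The mixing time is at least of order $N^2$, so the usual passage from mixing time to gap cannot yield more than $N^{-2}$. We estimate the Dirichlet form directly.

The proof has three steps. First we write the discrete curvature of an equilibrium interface as the divergence of a nearly local flow of spin flips. This replaces the path argument that moves a particle along the lattice in \cite{Sa}. Next, Feynman--Kac estimates as in \cite{KL} show that a mesoscopic bump flattens in diffusive time. Finally we turn this into a lower bound on the Dirichlet form near each curved point of the convex hull of the minus phase, and add up these bounds by a covering argument of Alexandrov--Bakelman--Pucci type. Monotone comparison with mesoscopic equilibrium interfaces was used in \cite{MT,CMT}, and the sweep in Subsection 3.5 goes back to \cite{Ma}. Our main equilibrium input is the Ornstein--Zernike theorem \cite{CIV,OV,AOV}.

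Section 2 contains the definitions and the three theorems. The lower bound on the gap is proved in Section 3 and the upper bound in Section 4. Section 5 treats the infinite system.

\section{Model and Main Results}
Fix $\beta>\beta_c$. Let $B_N(z)$ be the ball of radius $N$ around $z\in\Z^2$ in the sup norm, $B_N=B_N(0)$, and let $\partial V$ be the outer boundary of $V\subset\Z^2$. We write $\mu_V^\omega$ for the nearest-neighbour Ising measure in $V$ with boundary condition $\omega$ and no external field. For infinite $U$ the measures $\mu_U^\pm$ are defined as monotone limits. Put $\mu^\pm=\mu^\pm_{\Z^2}$ and $m^*=\mu^+(\si(0))>0$.

The heat-bath dynamics in $V$ has generator and Dirichlet form
\[
L_Vf=-\sum_{z\in V}c_z\,\si(z)\nabla_zf,\qquad
\D_V(f)=\frac12\sum_{z\in V}\langle c_z(\nabla_zf)^2\rangle .
\]
Here $c_z=(1+\exp\{2\beta\si(z)\sum_{y\sim z}\si(y)\})^{-1}$, the gradient $\nabla_zf$ is the value of $f$ with $\si(z)=+1$ minus its value with $\si(z)=-1$, and $\langle\cdot\rangle$ is the Gibbs expectation. Let $\mathrm{gap}(\La)$ be the spectral gap of $L_\La$ in $L^2(\mu_\La^+)$, and let $P_t$ be the semigroup on $\Z^2$. Constants $c,C>0$ depend only on $\beta$ unless stated otherwise.

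\begin{thm}\label{thm:low}
For every $N\ge1$ and every nonempty $\La\subset B_N$, we have $\mathrm{gap}(\La)\ge c/N$.
\end{thm}

\begin{thm}\label{thm:up}
For every $N\ge1$, we have $\mathrm{gap}(B_N)\le C/N$.
\end{thm}

\begin{thm}\label{thm:HF}
Let $\mathcal C(t)$ be the covariance of $\si_0(0)$ and $\si_t(0)$ for the stationary dynamics in $\mu^+$. Let $m(t)$ be the mean of $\si_t(0)$ when all spins are initially plus. For all large $t$,
\[
e^{-C\sqrt t}\le \mathcal C(t)\le e^{-c\sqrt t},\qquad
e^{-C\sqrt t}\le m(t)-m^*\le e^{-c\sqrt t}.
\]
Moreover, for every local function $f$ and every $t\ge0$,
\begin{equation}\label{eq:decay}
\Var_{\mu^+}(P_tf)\le C\,|\mathrm{supp}\,f|\,\|f\|_\infty^2\,e^{-c\sqrt t}.
\end{equation}
\end{thm}

\begin{rem}\label{rem:rates}
Consider any reversible flip rates of finite range, bounded above and below. Theorems \ref{thm:low} and \ref{thm:up} hold for them because the Dirichlet forms are comparable. The bound $\Var_{\mu^+}(P_tf)\le C_fe^{-c\sqrt t}$ holds as well; see Section 5.
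\end{rem}

\begin{rem}
We determine orders of magnitude only. We do not prove that $N\,\mathrm{gap}(B_N)$ or $t^{-1/2}\log\mathcal C(t)$ converges.
\end{rem}

\section{Proof of Theorem \ref{thm:low}}
We reduce the theorem to a local estimate, Theorem \ref{thm:key}, and reduce that to Proposition \ref{prop:meso} on a single interface. Subsections 3.4--3.7 supply the postponed proofs. At scale $n$, a quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\subsection{The Pure Phases}
Paths and clusters use nearest-neighbour steps. By \cite{CCS} and the FKG inequality, for all $U$ and $z$,
\begin{equation}\label{eq:ccs}
\mu_U^+(z\text{ lies on a minus path of diameter}\ge n)\le Ce^{-cn}.
\end{equation}
If some minus clusters are revealed together with their outer boundaries, the remaining spins again have a law of the form $\mu^+_{U'}$. Gibbs measures with ordered boundary conditions can be coupled monotonically so that every disagreement is joined, by a path of disagreements, to a place where the boundary conditions differ \cite{BMa}. These facts give the following locality property.

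\medskip\noindent
(L) Let two regions be separated by an annulus of width $n$ and area $O(n^2)$. Up to an error $Ce^{-cn}$ in total variation, their spins are independent under $\mu_U^+$, and the law in one region does not change when $U$ is modified in the other.
\medskip

The next lemma is proved in Subsection 3.5. It covers, in particular, the plus boundary condition on an arbitrary set.

\begin{lem}\label{lem:sub}
Let $V\subset B_r$ and $w=r^{3/4}$. Suppose that for some line the boundary condition is plus at distance more than $w$ on one side of the line, and minus at distance more than $w$ on the other. Then the mixing time in $V$ is at most $e^{Cw}$.
\end{lem}

We construct all dynamics from one family of Poisson clocks with uniform marks, on the time axis $\mathbb R$. The update rule preserves order. Let $\xi^U$ be the stationary process in $U$ obtained by starting from all plus at time $-\infty$, with plus spins outside $U$. Put $\xi^+=\xi^{\Z^2}$ and define $\xi^-$ symmetrically. W.o.p., no chain of rings at neighbouring sites covers a distance $\de^2/4$ in time $2\de$. We refer to this as finite speed.

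\begin{lem}\label{lem:bulk}
Let $\de$ be large and $\rho=\de^2$. Restrict sites and times to a region of size polynomial in $\de$. The following statements hold w.o.p., uniformly in $U$ and $\La$.

{\rm(a)} At time $\de$, the dynamics in $U$ started from all plus agrees with $\xi^U$. It also agrees with the dynamics started from a sample of $\mu_U^+$ independent of the future clocks.

{\rm(b)} For all $(z,t)$, every trajectory obeying the update rule in $B_\rho(z)\times[t-\de,t]$ satisfies $\xi^-_t(z)\le\si_t(z)\le\xi^+_t(z)$. The lower bound remains true if some sites are frozen to plus.

{\rm(c)} For $\La$ in the region, the dynamics in $\La$ started from $\xi_0^+|_\La$ agrees at time $\de^4$ with the one started from all plus.
\end{lem}

\begin{proof}
(a) Put $n=(\log\de)^{5/4}$. The process started from all plus is dominated by the dynamics in $U\cap B_n(z)$ with plus boundary condition. By Lemma \ref{lem:sub} the latter mixes in time $\de^{o(1)}$. By (L), the mean spin at $(z,\de)$ therefore exceeds $\mu_U^+(\si(z))$ by a negligible amount. The process dominates both stationary processes, so (a) follows.

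(b) Apply (a) and its spin-flipped version with $\de/2$ in place of $\de$, starting at all multiples of $\de/2$. Then use finite speed.

(c) Fix $z$. Let $z_1,\dots,z_m$ be the sites of $B_\de(z)\setminus\La$, and put $U_k=\Z^2\setminus\{z_1,\dots,z_k\}$. Suppose that $\si_{k\de}\ge\xi^{U_k}_{k\de}$ on $\La$. Setting the spin of $\xi^{U_k}_{k\de}$ at $z_{k+1}$ to plus gives a law with bounded density relative to $\mu^+_{U_{k+1}}$. By (a) and monotonicity, $\si_{(k+1)\de}\ge\xi^{U_{k+1}}_{(k+1)\de}$ on $\La$ w.o.p. Hence $\si\ge\xi^{U_m}$ at time $\de^4$. By (L) and (a), the means at $z$ of $\xi^{U_m}$ and of the process in $\La$ started from all plus differ negligibly.
\end{proof}

\subsection{The Key Estimate}
We may assume that $N$ is large. Put $\de=N^{1/1000}$ and $\rho=\de^2$, and extend configurations by plus outside $\La$. A site $z$ is \emph{good} for $\si$ if both of the following hold.
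\begin{itemize}
\item It lies on no minus path of diameter at least $\de$.
\item The dynamics in $B_\rho(z)$ with minus boundary condition, started from $\si$, satisfies $\si_\de(z)\ge\xi^+_\de(z)$ with probability at least $1-N^{-30}$.
\end{itemize}
Otherwise $z$ is \emph{bad}. Being good is an increasing property of the spins in $B_\rho(z)$. It holds w.o.p.\ under $\mu^+$, by \eqref{eq:ccs}, Lemma \ref{lem:bulk}(a) and finite speed. In particular, all bad sites lie within distance $\rho$ of $\La$.

For a constant $M$ chosen in Subsection 3.3, put
\[
\kappa(\ell)=M\ell^{-3/2}(\log\ell)^{1/2}.
\]
An \emph{$\ell$-block} is a square $B$ of side $\ell$ centred at a point of $\lfloor\ell/10\rfloor\Z^2$. Let $z_0$ be within $\ell/10$ of its centre, and let $p\in[-1,1]\cap N^{-1}\Z$. Use coordinates $(x,y)$ centred at $z_0$. We define $G_{B,z_0,p}$ as the event that $z_0$ is bad and every bad site of $B\cup\partial B$ satisfies
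\begin{equation}\label{eq:parabola}
y\le px-\tfrac12\kappa(\ell)x^2+1 .
\end{equation}
Let $G_B$ be the union of these events over $z_0$ and $p$.

\begin{thm}\label{thm:key}
For $N^{0.4}\le\ell\le N^{0.7}$, every $\ell$-block $B$ and every $f\in L^2(\mu_\La^+)$,
\[
\langle 1_{G_B}f^2\rangle\le \frac{C\ell^2}{\log N}\,\D_{B\cap\La}(f)+N^{-10}\langle f^2\rangle .
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Let $\ell_0$ be the smallest power of two with $\kappa(\ell_0)\le c_0/N$, where $c_0$ is a small constant. Put $\ell_j=2^{-j}\ell_0$ and $\kappa_j=\kappa(\ell_j)$ for $0\le j\le J$, where $J$ is the last index with $\ell_J\ge N^{0.4}$. Then $\kappa_0\asymp1/N$ and $2\le\kappa_{j+1}/\kappa_j\le3$. Let $n_j(\si)$ be the number of $\ell_j$-blocks $B$ with $\si\in G_B$. We claim that if $\si$ has a bad site, then
\begin{equation}\label{eq:cover}
1\le C\sum_{j<J}\kappa_j\ell_j\,n_j(\si)+2n_J(\si).
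\end{equation}

Let $g(p)$ be the maximum of $y-px$ over the bad sites $(x,y)$. This function is convex, and $x(p)=-g'(p)$ is the abscissa of the maximizer. The measure $\nu=g''$ has mass at most $3N$. Define
\[
\Theta_j=\{p\in[-1,1]:\ \nu([p-\alpha,p+\alpha])\le\alpha/\kappa_j\ \text{ for }0<\alpha\le\kappa_j\ell_j\}.
\]
For $p\in\Theta_j$, a bad site $(x,y)$ and $|\alpha|\le\kappa_j\ell_j$, we have
\[
y-px\le g(p+\alpha)+\alpha x\le g(p)+\alpha(x-x(p))+\frac{\alpha^2}{2\kappa_j}.
\]
If $|x-x(p)|\le\ell_j$, take $\alpha=-\kappa_j(x-x(p))$. After rounding $p$, we obtain \eqref{eq:parabola} with $z_0$ the maximizer. Thus $\si\in G_B$ for an $\ell_j$-block centred near $z_0$.

The weak $L^1$ maximal inequality gives $|\Theta_0|\ge2-C\kappa_0N\ge1$. Now divide the horizontal axis into intervals of length $\ell_j$. At most $2n_j$ of them meet $x(\Theta_j)$. For such an interval $I$, the slopes with $x(p)\in I$ form an interval whose interior has $\nu$-mass at most $\ell_j$. Discard the slopes within $\kappa_{j+1}\ell_{j+1}$ of its ends and apply the maximal inequality again. This shows that all its slopes in $[-1,1]$ belong to $\Theta_{j+1}$, except for a set of measure $C\kappa_j\ell_j$. Therefore $|\Theta_j|\le|\Theta_{j+1}|+C\kappa_j\ell_jn_j$. Since $|\Theta_J|\le2n_J$, this proves \eqref{eq:cover}.

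Each site lies in a bounded number of $\ell_j$-blocks, and $\kappa_j\ell_j^3=M^2\kappa_j^{-1}\log\ell_j$. Let $G_0$ be the event that there is no bad site. By \eqref{eq:cover} and Theorem \ref{thm:key},
\begin{equation}\label{eq:hardy}
\langle1_{G_0^c}f^2\r\rangle\le C\Big(\sum_{j<J}\kappa_j^{-1}+\ell_J^2\Big)\D_\La(f)+o(1)\langle f^2\rangle
\le CN\,\D_\La(f)+o(1)\langle f^2\rangle .
\end{equation}

Let $f$ be a normalized eigenfunction with mean zero and eigenvalue $\lambda=\mathrm{gap}(\La)$. We may assume $\lambda\le\de^{-4}$. Starting from $G_0$, with probability $1-o(1)$ the process dominates $\xi^+$ on $\La$ at time $\de$. By Lemma \ref{lem:bulk}(c), it is then coupled with the stationary process at time $t=\de+\de^4$. The Cauchy--Schwarz inequality gives, on $G_0$,
\[
|e^{tL_\La}f|^2\le o(1)\big(e^{tL_\La}f^2+1\big).
\]
Hence $\langle1_{G_0}f^2\rangle=o(1)$, and \eqref{eq:hardy} yields $1-o(1)\le CN\lambda$.
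\end{proof}

\subsection{Mesoscopic Interfaces}
For $A>0$ and $|p|\le1$, put $a=A(\ell\log\ell)^{1/2}$ and $W=[-\ell,\ell]\times[-2\ell,2\ell]$. The \emph{level} of a site $(x,y)$ is $Y=(y-px)/a$.

\begin{prop}\label{prop:meso}
Let $\psi$ be a continuous, piecewise $C^1$ function on $[-2,2]$ with $\psi(-2)=\psi(2)$, and let $0<\eta<1$. There are constants $C_0\ge1$ and $\e,T>0$, depending only on $\beta,\psi,\eta$, with the following property. Given $K$, let $A$ be sufficiently large, and then let $\ell$ be sufficiently large. For each $|p|\le1$ there is a process $\zeta$, built from the clocks and independent randomness, that obeys the update rule in $W$ for $t\ge0$. With probability at least $1-\ell^{-K}$, in $W$ and for $0\le t\le\ell^3$, it satisfies $\xi^-\le\zeta\le\xi^+$ and the following.

{\rm(i)} For $t\le\e\ell^2$, we have $\zeta=\xi^+$ where $Y\ge\psi(x/\ell)+\eta$, and $\zeta=\xi^-$ where $Y\le\psi(x/\ell)-\eta$. If $\psi$ is constant, this holds for all $t\le\ell^3$.

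{\rm(ii)} We have $\zeta=\xi^-$ where $Y\le-C_0$.

{\rm(iii)} At some time $t_1\in[\e\ell^2,T\ell^2]$, we have $\zeta=\xi^+$ where $Y\ge\psi(2)+\eta$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Take $\eta=1/10$ and $K=60$. Let $\zeta$ correspond to the profile $\psi$ that equals $1$ on $[-1,1]$ and decreases linearly to $-1$ at $\pm2$. Let $\zeta'$ correspond to the constant profile $-1/2$. Use the constants $C_0,T$ of $\zeta$ and a common $A$. Set $M=50(C_0+1)A$ and $t_*=T\ell^2$.

We first choose a dynamics that does not depend on $(z_0,p)$. Reveal the minus sites of $B\cup\partial B$ that are joined to $\partial B$ by a minus path in $B\cup\partial B$ staying within distance $2\de$ of $\partial B$. Remove them and their neighbours from $B$, and call the remainder $V(\si)$. This set is unchanged by flips inside it. Hence the dynamics that updates only $V(\si)\cap\La$ is reversible for $\mu_\La^+$, with Dirichlet form at most $\D_{B\cap\La}$. Denote its semigroup by $S_t$. Let $Z$ be the set of minus sites of $\partial V$. Each of them lies on a minus path of diameter at least $\de$, and so is bad.

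We claim that for $G=G_{B,z_0,p}$,
\begin{equation}\label{eq:return}
\sup_{\si\in G}S_{t_*}(\si,G)\le N^{-20}.
\end{equation}
Fix $\si\in G$. Replace all spins outside $(V\cap\La)\cup Z$ by plus, which does not affect the evolution in $V\cap\La$. Sites of $Z$ are within $2\de+2$ of $\partial B$ and satisfy \eqref{eq:parabola}. So they have either $|x|\ge\ell/5$ or $y-px\le-\ell/10$. By the choice of $M$, every site within $2\rho$ of $Z$ has level at most $-C_0$.

Let $O$ be the set of sites of $V\cap\La$ at distance more than $2\rho$ from $Z$. We work on the event that the conclusions of Proposition \ref{prop:meso} hold for $\zeta$ and $\zeta'$, and that the following two statements hold.
\begin{itemize}
\item For $\de\le t\le t_*$, we have $\si_t\ge\xi_t^-$ at all sites of $B\cup\partial B$ farther than $\rho$ from $Z$.
\item We have $\si_\de\ge\xi_\de^+$ at all sites of $O$ that are good for $\si$.
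\end{itemize}
By Lemma \ref{lem:bulk}(b) and the definition of good sites, this event has probability at least $1-N^{-21}$.

A site of $\partial O$ is either frozen to plus or at distance $2\rho$ from $Z$. In the second case $\si\ge\xi^-=\zeta=\zeta'$ there. Thus $\si$ dominates both $\zeta$ and $\zeta'$ on $\partial O$ during $[\de,t_*]$. At time $\de$, good sites of $O$ satisfy $\si\ge\xi^+\ge\zeta$. Bad sites have level at most $1/a$, so they satisfy $\si\ge\xi^-=\zeta$. By monotonicity, $\si\ge\zeta$ on $O$ throughout $[\de,t_*]$.

At the time $t_1$ of (iii), $\zeta=\xi^+$ above level $-0.9$, whereas $\zeta'=\xi^-$ below level $-0.6$. Hence $\si\ge\zeta\ge\zeta'$ on $O$ at time $t_1$, and $\si\ge\zeta'$ afterwards. Since $\zeta'=\xi^+$ above level $-0.4$, we get $\si_{t_*}\ge\xi^+_{t_*}$ on $B_\rho(z_0)$. The site $z_0$ is good for $\xi^+_{t_*}$ w.o.p. This proves \eqref{eq:return}.

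By symmetry of $S_t$ and \eqref{eq:return}, the operator norms satisfy
\[
\|1_GS_{t_*/2}\|^2=\|1_GS_{t_*}1_G\|\le N^{-20}.
\]
Summing over at most $N^3$ pairs $(z_0,p)$ gives $\|1_{G_B}S_{t_*/2}\|^2\le N^{-17}$. Write $f=f_1+f_2$, where $f_1$ is the spectral component with eigenvalues at most $t_*^{-1}\log N$. Then $f_1=S_{t_*/2}f_3$ with $\|f_3\|^2\le N\|f\|^2$, so $\|1_{G_B}f_1\|^2\le N^{-16}\|f\|^2$. On the other hand, $\|f_2\|^2\le t_*(\log N)^{-1}\D_{B\cap\La}(f)$. The theorem follows.
\end{proof}

\subsection{The Equilibrium Interface}
Split the dual edges separating unequal spins into contours, using a fixed diagonal rule at vertices of degree four. Let $q(\gamma)$ be the infinite-volume weight of an open contour \cite{PV}. After normalization, $q$ is the law of the open contour when the domain walls have sources at its two endpoints.

We use the Ornstein--Zernike theorem of \cite{CIV}, in the form with independent pieces of \cite{OV} and \cite[Theorem 3.4]{AOV}; see \cite{IOSV} for its use with Peierls contours. Let $\mathbf t$ be the point of the Wulff shape dual to the direction $(1,p)$. The theorem provides a probability measure on finite paths, called \emph{pieces}, and two finite measures on end pieces. All three have exponential tails for the diameter. On paths from $u$ to $v$, the measure $e^{\mathbf t\cdot(v-u)}q$ is within $Ce^{-c|v-u|}$ in total variation of the measure obtained by concatenating a left end piece, any number of independent pieces and a right end piece. The displacements of the pieces generate $\Z^2$, and their mean is a positive multiple of $(1,p)$. Nearby slopes are obtained by exponential tilting, so all constants are uniform in $|p|\le1$.

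We group the pieces between regeneration times of the first coordinate of their walk. This preserves independence, exponential tails and aperiodicity, so we may assume that every piece advances horizontally by at least one.

Let $\gamma$ be the bi-infinite concatenation of independent pieces that is stationary under horizontal shifts, with its vertical position distributed by counting measure. Given $\gamma$, freeze the spins bordering it and sample the two sides independently, with a law $\mu^+_U$ above and a law $\mu^-_{U'}$ below. This defines a $\si$-finite measure $\Pi$ invariant under $\Z^2$. A \emph{defect} is a minus cluster above $\gamma$ or a plus cluster below it.

Define $F_x$, up to a constant, by $F_x(y)-F_x(y-1)=-\si(x,y)$. The \emph{height} $h_x$ is the smallest maximizer of $F_x$. It depends only on column $x$. We write $\Delta h_x=h_{x+1}-2h_x+h_{x-1}$. The restriction of $\Pi$ to $\{h_x=y\}$ is a probability measure. On functions invariant under vertical shifts all these restrictions agree, and we denote them by $\mathbb P$ and $\mathbb E$.

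\begin{lem}\label{lem:eq}
The following hold uniformly in $|p|\le1$.

{\rm(a)} With probability $1-Ce^{-cn}$, the contour meets column $0$ only within distance $n$ of $h_0$, and $F_0(h_0+y)\le F_0(h_0)-c|y|$ for all $|y|\ge n$.

{\rm(b)} The restriction of $\Pi$ to $\{h_x=y\}$ satisfies the DLR equations in every finite set disjoint from column $x$.

{\rm(c)} $\mathbb P(|h_x-h_0-px|>s)\le C\exp(-c\min\{s^2/|x|,s\})$.

{\rm(d)} Let $\psi,\eta,a$ be as in Subsection 3.3, with $\psi$ extended by a constant. For large $\ell$, the probability that $h_x-px-a\psi(x/\ell)$ oscillates by at most $\eta a$ on $|x|\le2\ell+1$ is at least $\ell^{-C_1A^2}$. Here $C_1$ depends only on $\beta$ and $\psi$.

{\rm(e)} Consider polynomially many abscissae $x_i$ at mutual distance at least $n^2$. The configurations in $B_n((x_i,h_{x_i}))$, recentred, are independent up to a negligible error in total variation.

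{\rm(f)} Fix a large constant $b$. Let $Q_r=[-r,r]\times(h_{2r+1}+[-br,br])$, and let $E_r$ denote the Gibbs average over the spins in $Q_r$. Then $\mathbb E|E_r\Delta h_0|\le Ce^{-cr}$.
\end{lem}

\begin{proof}
(a) The $i$-th piece away from column $0$ can reach it only if its diameter is at least $|i|-1$. So the intersection of $\gamma$ with the column has a diameter with exponential tail. It remains to show that under $\mu_U^+$ the sum of $n$ consecutive spins in a column exceeds $cn$ with probability $1-Ce^{-cn}$. Repeatedly reveal the minus clusters, with their boundaries, that meet the next $s$ sites lying above everything revealed so far. Given the past, the sum over these $s$ sites has mean at least $sm^*$. By \eqref{eq:ccs}, the overshoot beyond them has an exponential tail and mean $O(\log s)$. For large fixed $s$, the exponential Chebyshev inequality gives the claim.

(b) Sum the measures $e^{\mathbf t\cdot(v-u)}q$ over all sources $u$ and $v$ on two vertical lines at distance $n$ to the left and right of the origin. The resulting spin measure, with the plus phase on top, satisfies the DLR equations between the lines. By the Ornstein--Zernike theorem, the renewal theorem and (L), it converges near the interface to a multiple of $\Pi$. The bound (a) holds uniformly along this sequence, so the equations pass to the limit.

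(c) This is the Bernstein inequality for the independent pieces, combined with (a).

(d) Tilt the law of a piece starting at abscissa $x$ so that its mean slope becomes $p+a\psi'(x/\ell)/\ell$. The total relative entropy is $O(a^2/\ell)$. Under the tilted law the event has probability tending to one, because $a\gg\sqrt\ell$. Apply the entropy inequality.

(e) An aperiodic renewal process with exponential tails couples exponentially fast with its stationary version. So the portions of $\gamma$ near the $x_i$ are nearly independent. Now apply (a) and (L).

(f) Put $g_x=h_{x+1}-h_x$, so that $\Delta h_0=g_0-g_{-1}$. Call the \emph{middle part} of $\gamma$ the shortest string of pieces whose endpoints span $[-r/4,r/4]$ horizontally. Given this part, the pieces on its left and on its right, listed outward, are two independent i.i.d.\ sequences. Take the shortest initial strings of these sequences such that the left one is horizontally longer by exactly one. By aperiodicity their total diameter has an exponential tail.

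Exchange these two strings. The exchange is a weight-preserving bijection between sets of full measure; its inverse is the same rule with left and right interchanged. The total displacement is unchanged, so the remote parts of $\gamma$ can be kept in place. The middle part then moves one column to the left, and by some vertical amount. Modulo vertical shifts, the new contour $\gamma'$ has the same law as $\gamma$.

Outside an event of probability $Ce^{-cr}$, the two contours differ only at distance at least $r/4$ from $Q_r^c$, and $\gamma'$ is a translate of $\gamma$ within distance $r/8$ of column $0$. By (a) and (L), we can couple the spins so that, with an error of the same order, $\si=\si'$ outside $Q_r$ and $g_0(\si)=g_{-1}(\si')$. The function $\Phi=\operatorname{sign}E_r\Delta h_0$ then has the same value at $\si$ and $\si'$. Hence $\mathbb E[\Phi\,(g_0-g_{-1})]=O(e^{-cr})$, which is (f).
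\end{proof}

\subsection{Subexponential Mixing}
\begin{lem}\label{lem:screen}
Let $U\subset B_r$, let $H$ be a half-plane, and let $\omega=+$ on $\partial U\cap H$. Put $w=r^{3/4}$. W.o.p.\ under $\mu_U^\omega$, there is no minus path of diameter at least $w/2$ in $\{z\in U:\mathrm{dist}(z,H^c)\ge3w\}$, the distance being Euclidean.
\end{lem}

\begin{proof}
Let $E$ be the decreasing event that such a path exists. If $H$ contains $B_{r+1}$, use \eqref{eq:ccs}. Otherwise, Lemma \ref{lem:eq}(a)--(c) and the lattice symmetries provide a probability measure $\pi$, Gibbs in $B_{2r}$, whose interface there stays w.o.p.\ at depth between $3w/2$ and $5w/2$ inside $H$. We choose the orientation so that the minus phase is on the side of $H^c$. Then $\pi(E)$ is negligible.

Under $\pi$, reveal the plus clusters of $U\cup\partial U$ that meet $H^c$, together with their boundaries. Let $U'$ be the unrevealed part of $U\cap H$. W.o.p.\ it contains all the sites on which $E$ depends. The spins on $\partial U'$ are minus, except possibly on $\partial U\cap H$. Hence the conditional law in $U'$ is dominated by $\mu_U^\omega$. It follows that $\mu_U^\omega(E)\le2\pi(E)$.
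\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
Measure signed distance to the line in units of $w$, with the plus side positive. Let $V_k$ be the part of $V$ below distance $k$. Let $\mu_k$ be the Gibbs measure in $V_k$, with plus spins in $V\setminus V_k$ and the given boundary condition outside $V$. We claim that the marginals of $\mu_k$ and $\mu_{k+1}$ on $V_{k-9}$ differ negligibly.

In the monotone coupling, a disagreement in $V_{k-9}$ requires a path from $V_{k-9}$ to $V_{k+1}\setminus V_k$ that is minus under $\mu_{k+1}$ and plus under $\mu_k$. If $k\ge5$, Lemma \ref{lem:screen} applied to $\mu_{k+1}$ excludes a minus crossing of the layer $[k-1,k]$. If $k\le4$, put $k'=\min(k,-1)$. The boundary condition of $\mu_k$ is minus below $k'$, so the spin-flipped lemma excludes a plus crossing of $[k'-4,k'-3]$. This proves the claim.

Thus resampling the slab $V_{k+1}\setminus V_{k-9}$ transforms $\mu_k$ into $\mu_{k+1}$, up to a negligible error. An upward sweep through the $O(r^{1/4})$ slabs brings the all-plus configuration to equilibrium. A downward sweep does the same for the all-minus configuration. By monotonicity, the two sweeps in succession couple all initial states w.o.p.

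If each slab is resampled at rate one, this sequence of updates occurs in unit time with probability at least $\exp(-Cr^{1/4}\log r)$. So this block dynamics has a gap at least of that order. Each slab has cut-width $O(w)$, so its single-site relaxation time is at most $e^{Cw}$ for every boundary condition \cite{BKMP}. Each site lies in at most ten slabs. Comparison of Dirichlet forms bounds the relaxation time in $V$ by $e^{Cw}$. The mixing time is larger by at most a factor $Cr^2$.
\end{proof}

\subsection{Curvature as a Divergence}
A \emph{flow} is a family $J=(J_z)$ of functions such that $J_z$ does not depend on $\si(z)$. Its divergence is $\operatorname{div}J=\sum_zc_z\si(z)J_z$. For a finitely supported flow and a measure that is Gibbs on its support,
\begin{equation}\label{eq:parts}
\langle f\operatorname{div}J\rangle=\tfrac12\sum_z\langle c_zJ_z\nabla_zf\rangle .
\end{equation}

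\begin{prop}\label{prop:flow}
Let $n=\ell^{1/100}$. There are flows $J^x$ such that the following hold w.o.p.\ under $\mathbb P$. For $|x|\le2\ell$, the flow $J^x$ vanishes outside $B_n((x,h_x))$ and $|\Delta h_x-\operatorname{div}J^x|\le\ell^{-10}$. Moreover,
\begin{equation}\label{eq:energy}
\sum_z\Big(\sum_{|x|\le2\ell}|J_z^x|\Big)^2+\sum_{|x|\le2\ell}\sum_z(\nabla_zh_x)^2\le C\ell .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: domains with fast mixing.} Let $Q_r^+$ be the rectangle concentric with $Q_r$ and twice as large. Put $w=r^{3/4}$ and $s=r^{2/3}$. A \emph{candidate} consists of a rectangle $R$ with $R\cup\partial R\subset Q_r^+$ and a nonvertical line through two dual sites of $Q_r^+$. There are polynomially many candidates.

Call a site \emph{wrong} if it is minus and more than $w$ above the line, or plus and more than $w$ below it. Remove from $R$ the wrong clusters of $R\cup\partial R$ that meet $\partial R$, together with their neighbours. The remaining set $V$ is unchanged by flips inside it. No site of $\partial V$ is wrong, so Lemma \ref{lem:sub} applies to $V$. The candidate \emph{succeeds} if $V\supset Q_r$. Success depends only on the spins outside $Q_r$. Let $\mathcal G_r$ be the event that some candidate succeeds. We claim that
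\begin{equation}\label{eq:success}
\mathbb P(\mathcal G_r^c)\le Ce^{-cr}.
\end{equation}

Call a piece or a defect \emph{large} if its diameter is at least $s$. With probability $1-Ce^{-cr}$, the pieces meeting the columns $[-3r,3r]$ have total diameter $O(r)$, and the large ones have total diameter at most $r/200$. With the same probability, the large defects meeting $Q_r^+$ have total diameter at most $r/200$. Indeed, revealing them one at a time and using \eqref{eq:ccs} shows that this total has a bounded exponential moment.

On these events we can choose two columns, with abscissae in $\pm[5r/4,7r/4]$, at distance more than $3s$ from all these large objects. By averaging, we can also require that the pieces within $3s$ of each column have total diameter $O(s)$. Choose similarly two rows, at vertical distance between $5br/4$ and $7br/4$ from the centre, that avoid the large defects. Let these four lines form $\partial R$, and let the line of the candidate join points of $\gamma$ next to the two columns. Since $b$ is large and $s\ll w$, every wrong site of $\partial R$ belongs to a defect that is not large. Hence the candidate succeeds, which proves \eqref{eq:success}.

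\emph{Step 2: summation over scales.} Let $r_k=4^k$, and index the objects at scale $r_k$ by $k$. Put $v_0=\Delta h_0$ and
\[
v_{k+1}=1_{\mathcal G_k}E_kv_k+1_{\mathcal G_k^c}v_k .
\]
Each step is a conditional expectation, so $\|v_k\|_q\le\|v_0\|_q<\infty$ in $L^q(\mathbb P)$ for all $1\le q<\infty$.

For $j<k$, the function $1_{\{Q_j\subset Q_k\}}(v_{j+1}-v_j)$ has mean zero under resampling of $Q_j$. It is therefore annihilated by $E_k$. By Lemma \ref{lem:eq}(c), the event $Q_j\not\subset Q_k$ has probability at most $Ce^{-cr_k}$. Lemma \ref{lem:eq}(f), \eqref{eq:success} and H\"older's inequality now give
\begin{equation}\label{eq:small}
\|v_k\|_q\le C_qe^{-c_qr_k}.
\end{equation}

Order the candidates at scale $r_k$. Let $f_\alpha$ equal $v_k-E_kv_k$ when $\alpha$ is the first successful candidate, and zero otherwise. Then $v_k-v_{k+1}=\sum_\alpha f_\alpha$. Each $f_\alpha$ has mean zero under resampling of $Q_k$, and hence under resampling of its domain $V_\alpha$. Define
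\[
J^{(k)}_z=\sum_\alpha1_{\{z\in V_\alpha\}}\nabla_z(-L_{V_\alpha})^{-1}f_\alpha .
\]
This is a flow supported in $Q_k^+$, with divergence $v_k-v_{k+1}$. On functions of mean zero, the $L^q$ norm of $(-L_{V_\alpha})^{-1}$ is at most a constant times the mixing time. By Lemma \ref{lem:sub} and \eqref{eq:small},
\begin{equation}\label{eq:Jk}
\Big\|\sum_z|J_z^{(k)}|\Big\|_q\le C_q\exp(Cr_k^{3/4}-c_qr_k).
\end{equation}
Let $J^0$ be the sum of the $J^{(k)}$ with $r_k\le n^{1/4}$, and let $J^x$ be its horizontal translates. The assertions on the support and the divergence follow from Lemma \ref{lem:eq}(c) and \eqref{eq:small}.

\emph{Step 3: the energy bound.} By the Cauchy--Schwarz inequality, the left side of \eqref{eq:energy} is at most $C$ times the sum, over $|x|\le2\ell$, of the translates of
\[
X=\sum_z(1+|z_1|)^2(J_z^0)^2+\sum_z(\nabla_zh_0)^2 .
\]
By \eqref{eq:Jk} and Lemma \ref{lem:eq}(a), each moment of $X$ is bounded uniformly in $\ell$ and $p$. To compute $J^0$ we only evaluate heights of nearby columns in configurations that differ from $\si$ at $O(n^{1/2})$ sites. By Lemma \ref{lem:eq}(a), w.o.p.\ such changes move no height by more than $n/10$, and the new heights can be read off in $B_n((0,h_0))$. Thus $X$ agrees w.o.p.\ with a function of the spins in this box that is bounded by $n$. Split the sum over $x$ into residue classes modulo $\lceil n^2\rceil$. Lemma \ref{lem:eq}(e) and Hoeffding's inequality give \eqref{eq:energy}.
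\end{proof}

\subsection{Proof of Proposition \ref{prop:meso}}
Let $\pi$ be the restriction of $\Pi$ to $\{h_{2\ell+1}=\lfloor p(2\ell+1)+a\psi(2)\rfloor\}$. Run the dynamics in $[-2\ell,2\ell]\times[-4\ell,4\ell]$ with the exterior frozen. It is reversible for $\pi$, by Lemma \ref{lem:eq}(b). Put $H(x)=(h_x-px)/a$ and $\de=\ell^{1/100}$.

Let $\zeta$ be this dynamics started at time $-2\de$ from $\pi$ conditioned on
\[
|H(x)-\psi(x/\ell)|\le\eta/10\qquad(|x|\le2\ell+1).
\]
By Lemma \ref{lem:eq}(d), the law of $\zeta$ has density at most $\ell^{C_1A^2}$ relative to the stationary process. For $A^2>K+1$ we may therefore discard finitely many events of stationary probability at most $\ell^{-(C_1+1)A^2}$. The total jump rate is $O(\ell^2)$. So the stationary probability of visiting a set during time $\ell^3$ is at most $\ell^6$ times its measure.

\emph{Regularity in space.} By Lemma \ref{lem:eq}(c), for a constant $C_2$ independent of $A$, we may assume that at all times
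\begin{equation}\label{eq:holder}
|H_t(x)-H_t(x')|\le C_2(|x-x'|/\ell)^{1/2}+\ell^{-1/4}.
\end{equation}
The heights at $\pm(2\ell+1)$ do not change. Hence $|H_t|\le C_0-1$ for a constant $C_0$ independent of $A$. If $\psi$ is constant, we start instead from $\pi$ itself. In that case Lemma \ref{lem:eq}(c) gives $|H_t-\psi|\le\eta/2$ at all times, once $A$ is large.

\emph{Regularity in time.} Let $\Omega$ be the set on which the conclusions of Proposition \ref{prop:flow} hold. W.o.p., the process and all its single-flip neighbours stay in $\Omega$. We may therefore suppress the jumps into and out of $\Omega$, which preserves reversibility.

Let $X=\sum_{|x|\le2\ell}\phi(x)h_x$ with $|\phi|\le1$. The symmetric part of $e^{-\theta X}Le^{\theta X}$ is bounded above by $\sup\sum_zc_z(\cosh(\theta\nabla_zX)-1)$, the sum being over the allowed flips. By \eqref{eq:energy}, for $|\theta|\le\ell^{-1/2}$ the stationary process satisfies
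\[
E\,e^{\theta(X_t-X_s)}\le e^{C\theta^2\ell|t-s|}.
\]
For $|t-s|\le\e'\ell^2$, an increment larger than $\eta'\ell a$ thus has probability at most $2\ell^{-c\eta'^2A^2/\e'}$. We take a union bound over a time grid of mesh $\ell^{-3}$. W.o.p.\ each grid interval contains at most $(\log\ell)^2$ jumps, each changing $X$ by $O(\sqrt\ell)$. Apply this to the indicators $\phi$ of finitely many short intervals, and use \eqref{eq:holder}. For every $\eta'>0$ we find $\e'>0$, independent of $A$, such that we may assume
\begin{equation}\label{eq:time}
\sup_x|H_t(x)-H_s(x)|\le\eta'\qquad(|t-s|\le\e'\ell^2).
\end{equation}
In particular, $|H_t(x)-\psi(x/\ell)|\le\eta/2$ for $t\le\e\ell^2$, with a suitable $\e$.

\emph{Flattening.} Put $\ell'=2\ell-\lceil\sqrt\ell\rceil$ and fix $|x_0|<\ell'$. Let $Z$ be $H(x_0)$ minus the linear interpolation at $x_0$ of the values $H(\pm\ell')$. The Green function of the discrete Laplacian on $(-\ell',\ell')$ is bounded by $\ell$. Hence $aZ/\ell=\sum_{|x|<\ell'}\phi(x)\Delta h_x$ with $|\phi|\le1$.

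Let $J=\sum_x\phi(x)J^x$, set to zero on suppressed flips and outside the updated box. Then $\sum_zJ_z^2\le C\ell$ everywhere. By Proposition \ref{prop:flow}, $aZ/\ell=\operatorname{div}J+O(\ell^{-9})$ along the trajectory, w.o.p. By \eqref{eq:parts}, for $\langle f^2\rangle=1$,
\[
\theta\langle f^2\operatorname{div}J\rangle-\D(f)\le C\theta^2\ell .
\]
Let $s(t)=\pm1$ be a deterministic step function. The Feynman--Kac formula and Chebyshev's inequality bound the stationary probability of
\[
\int_0^{T\ell^2}s(t)Z_t\,dt\ge\eta'T\ell^2
\]
by $\ell^{-c\eta'^2TA^2}$ plus a negligible term. For large $T$, independent of $A$, this event can be discarded. We do so for the finitely many $s$ that are constant on consecutive intervals of length $\e'\ell^2$. By \eqref{eq:time}, the time average of $|Z_t|$ is then at most $C\eta'$.

Apply this to a finite set of points $x_0$, fine enough for \eqref{eq:holder}, and choose $\eta'$ small in terms of their number. There is then a time in $[T\ell^2/2,T\ell^2]$ at which all the corresponding $|Z|$ are at most $\eta/10$. The values $H(\pm\ell')$ stay within $\eta/10+o(1)$ of $\psi(2)$. At this time, therefore, $|H-\psi(2)|\le\eta/2$ everywhere.

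\emph{The two phases.} Lemma \ref{lem:bulk}(b) gives $\xi^-\le\zeta\le\xi^+$ in $W$. Under $\pi$, condition on $\gamma$ and suppose that $B_{2\de^2}(z)$ lies above it. By (L), the law in $B_{\de^2}(z)$ differs negligibly from $\mu^+$. By Lemma \ref{lem:bulk}(a) and finite speed, w.o.p.\ the spin at $z$ then agrees with $\xi^+$ between $\de$ and $2\de$ time units later. The same holds below $\gamma$ with $\xi^-$. Apply this at all multiples of $\de$. By Lemma \ref{lem:eq}(a), w.o.p.\ $\gamma$ stays within $\de$ of the heights. Together with \eqref{eq:holder} and \eqref{eq:time}, the three bounds on $H$ now give (i), (ii) and (iii). \qed

\section{Proof of Theorem \ref{thm:up}}
We first show that a droplet does not disappear too quickly.

\begin{prop}\label{prop:survive}
There is $c_1>0$ with the following property. Suppose that $\si$ obeys the update rule in $B_N$. Suppose also that its initial state is independent of the clocks and is stochastically dominated by $\mu^-$ on $B_N$. Then $\si_t(0)=\xi_t^-(0)$ at $t=c_1N^2$, with probability tending to one.
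\end{prop}

\begin{proof}
Put $\de=N^{1/1000}$. By Lemma \ref{lem:bulk}, w.o.p.\ in $B_{0.9N}$ we have $\si_\de=\xi^-_\de$, and $\xi^-\le\si\le\xi^+$ during $[\de,N^2]$. Redefine $\si$ to be $\xi^-$ in this box before time $\de$. Call $(z,t)$ a \emph{discrepancy} if $\si_t(z)\ne\xi_t^-(z)$. Let $O_t$ be the Euclidean disc centred at the origin with radius $N/2-vt/N$, where $v$ is chosen below. Put $c_1=\min\{1,1/(4v)\}$.

Let $t_0\le c_1N^2$ be the first time at which $O_t$ contains a discrepancy, say at $z_0$. A discrepancy is created only next to an existing one, so $z_0$ is within distance one of the circle. Choose $\ell$ such that $a=(1+o(1))\ell^2/N$, and centre $W$ at $z_0$. After a lattice symmetry, there are $p\in[-1,1]\cap N^{-1}\Z$ and an absolute constant $C_3$ such that, for $t_0-\ell^2\le t<t_0$, the set $W$ has no discrepancy in
\begin{equation}\label{eq:disc}
y-px\le-C_3x^2/N+v(t_0-t)/N-C_3 .
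\end{equation}

Apply Proposition \ref{prop:meso} with $\psi(u)=1-(C_3+3)u^2$, $\eta=1/2$ and large $K$, and set $v=8/\e$. By a union bound, its conclusions hold with probability tending to one simultaneously for all centres, orientations, slopes in $N^{-1}\Z$ and integer starting times in our range. Use a starting time in $[t_0-\e\ell^2,t_0-\e\ell^2/2]$.

At that time, and on the sides of $W$ until $t_0$, every site either satisfies \eqref{eq:disc} or has level at least $\psi(x/\ell)+\eta$. In the first case $\si=\xi^-\le\zeta$, and in the second $\si\le\xi^+=\zeta$. By monotonicity, $\si\le\zeta$ in $W$ up to time $t_0$. But $\zeta=\xi^-$ at $(z_0,t_0)$, because $0\le\psi(0)-\eta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:up}]
Let $\pi$ be either $\mu^+_{B_{N+1}}$ or $\mu^+$, with the corresponding semigroup $S_t$. The event that all spins on $\partial B_N$ are minus has $\pi$-probability at least $e^{-CN}$. Given this event, the law in $B_N$ is $\mu^-_{B_N}$, which is dominated by $\mu^-$. By Proposition \ref{prop:survive}, the conditional mean of $\si_t(0)$ at $t=c_1N^2$ is $-m^*+o(1)$. Its unconditional mean is at least $m^*$. Therefore, for large $N$,
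\begin{equation}\label{eq:varlow}
\Var_\pi\big(S_{c_1N^2}\,\si(0)\big)\ge e^{-CN}.
\end{equation}
In the box, the left side is at most $\exp\{-2c_1N^2\,\mathrm{gap}(B_{N+1})\}$. The theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:HF}}
By reversibility, $\mathcal C(2t)=\Var_{\mu^+}(P_t\si(0))$, and this is nonincreasing in $t$. So \eqref{eq:varlow} gives $\mathcal C(t)\ge e^{-C\sqrt t}$. By monotonicity, a stationary process disagrees at $(0,t)$ with the process started from all plus with probability $(m(t)-m^*)/2$. Comparing two independent stationary initial states with the all-plus state, we obtain
\[
\Var_{\mu^+}(P_tf)\le C\,|\mathrm{supp}\,f|\,\|f\|_\infty^2\,(m(t)-m^*).
\]
It remains to prove that $m(t)-m^*\le Ce^{-c\sqrt t}$.

Let $R=2^n$. For $0\le k\le n$, let $U_k$ be the set of sites with neither coordinate in $R/2+2^k\Z$. Then $U_0$ is empty, and $U_k$ is a union of squares of side $2^k-1$. Start from all plus. For $k=1,\dots,n$ in turn, run the dynamics in $U_k$ for a time $t_k=C_42^kR$, keeping the other spins plus. The resulting process dominates the unrestricted one.

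In each square of $U_k$, the measure $\mu^+_{U_{k-1}}$ is the equilibrium measure conditioned on a cross being plus. Its density is therefore at most $e^{C2^k}$. By Theorem \ref{thm:low}, after time $t_k$ its total variation distance from equilibrium in that square is at most
\[
\exp\{C2^k-c\,t_k2^{-k}\}\le e^{-R},
\]
if $C_4$ is large. Only the squares inside $(-R/2,R/2)^2$ affect the origin. There are $O(R^2)$ of them over all stages, and $\sum_kt_k\le2C_4R^2$. Together with (L), this gives
\[
m(2C_4R^2)\le m^*+Ce^{-cR}.
\]
Since $m(t)$ is nonincreasing, the theorem is proved. \qed

\medskip
Finally we justify the last assertion of Remark \ref{rem:rates}. Apply \eqref{eq:decay} at time $R^2$, and split the spectrum at $c'/R$ with $c'$ small. For every local $f$ and every $R\ge1$, this gives
\[
\Var_{\mu^+}(f)\le CR\,\D_{\Z^2}(f)+C\,|\mathrm{supp}\,f|\,e^{-cR}\|f\|_\infty^2 .
\]
Let $f_s$ be the evolution of $f$ under the other rates, and allow constants to depend on these rates. By finite speed, for $s\le t$ the function $f_s$ is within $C_fe^{-t}$ of a function supported in a box of side $C_ft$, both uniformly and in Dirichlet norm. With $R=\sqrt t$ we obtain
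\[
\frac{d}{ds}\Var_{\mu^+}(f_s)\le-\frac cR\Var_{\mu^+}(f_s)+C_ft^2e^{-cR}.
\]
Integration over $[0,t]$ gives $\Var_{\mu^+}(f_t)\le C_fe^{-c\sqrt t}$.

\end{document}
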